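\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sb}{\mathbb S}
\newcommand{\G}{\mathcal G}
\newcommand{\Zoll}{\mathcal Z}
\newcommand{\Hk}{\mathcal H_k}
\newcommand{\Res}{\mathcal R}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Sup-norms on Zoll surfaces]{Band invariants and sup-norms of eigenfunctions on Zoll surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sogge, Toth and Zelditch conjectured that generic Zoll manifolds do not have maximal eigenfunction growth. We prove this for Zoll metrics on $S^2$ and find the exact rate: for an open dense subset of the space of all such metrics, the largest sup-norm of a normalized eigenfunction of frequency about $\la$ is comparable to $\la^{1/3}(\log\la)^{-1/2}$. The proof combines pre-trace formulae and the mean ergodic theorem, applied to the flow of the band invariant, with a transversality theorem for Zoll deformations.
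\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a compact Riemannian manifold without boundary, of dimension $n\ge2$, and suppose that
$$(\Delta+\la^2)e_\la=0,\qquad \|e_\la\|_{L^2(M)}=1.$$
The local Weyl law \cite{H} gives $\|e_\la\|_{L^\infty}=O(\la^{\frac{n-1}2})$. One says that $(M,g)$ has \emph{maximal eigenfunction growth} if $O$ cannot be replaced here by $o$.

By \cite{SZ1}, maximal growth requires a point at which a set of directions of positive measure loops back. By \cite{STZ}, a set of positive measure must in fact be recurrent. For analytic metrics, Sogge and Zelditch \cite{SZ2} showed that the Perron--Frobenius operator of some first return map must have an invariant $L^2$ function. Their idea was to recognize the leading term of the pre-trace formula as an ergodic average of this unitary operator.

These tests exclude nothing on a \emph{Zoll manifold}, by which we mean one whose geodesics are all simple, closed and of length $2\pi$. There every first return map is the identity. The round sphere and the Zoll surfaces of revolution do have maximal growth. Nevertheless, it is conjectured in the introduction of \cite{STZ} that generic Zoll manifolds do not.

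In dimension two this is a question about $S^2$, since a Zoll metric on $\R P^2$ is round \cite{Be}. Let $\Zoll$ be the set of all smooth Zoll metrics on $S^2$, with the $C^\infty$ topology. It is infinite dimensional \cite{Gu}. Our main result proves the conjecture for surfaces and identifies the true order of growth.

\begin{theorem}\label{main}
There is an open dense set $\mathcal O\subset\Zoll$ such that for each $g\in\mathcal O$ there is a constant $C$ with
\begin{equation}\label{upper}
\|e_\la\|_{L^\infty}\le C\la^{\frac13}(\log\la)^{-\frac12},\qquad \la\ge2 .
\end{equation}
Moreover, for every large integer $k$, each orthonormal eigenbasis contains an element with $k<\la<k+1$ and
\begin{equation}\label{lower}
\|e_\la\|_{L^\infty}\ge C^{-1}\la^{\frac13}(\log\la)^{-\frac12}.
\end{equation}
\end{theorem}

No closeness to the round metric and no curvature condition is assumed. The proof also shows that for $g\in\mathcal O$ the multiplicities are $O(\log\la)$.

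\subsection{The band invariant}

We recall the structure of the spectrum of a Zoll manifold \cite{DG,W,CdV}. There is an integer $\mathfrak m$, equal to $2$ on $S^2$, such that the frequencies $\la_j$ lie in clusters $|\la_j-k-\mathfrak m/4|\le C/k$. Let $I_k$ index the $k$th cluster, let $\Hk$ be the span of the corresponding orthonormal eigenfunctions $e_j$, and let $\Pi_k$ be the projection onto $\Hk$. Then
$$A=\sum_k(k+\mathfrak m/4)\Pi_k,\qquad Q=-\Delta-A^2$$
are commuting classical pseudodifferential operators of orders $1$ and $0$, and $A$ has principal symbol $|\xi|$. We write $Qe_j=\mu_je_j$.

The principal symbol $H$ of $Q$ is the \emph{band invariant}. It is even and invariant under the geodesic flow. It defines unitary groups
$$U_x^tf=e^{itH}f,\qquad f\in L^2(S_x^*M),$$
which describe the wave group at $x$ after about $t\la$ returns. They take over the role of the Perron--Frobenius operators.

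\begin{theorem}\label{crit}
On a Zoll manifold of dimension $n\ge2$,
\begin{equation}\label{window}
\lim_{\delta\to0}\,\limsup_{k\to\infty}\;k^{1-n}\sup_{x,\mu}\sum_{j\in I_k,\ |\mu_j-\mu|\le\delta}|e_j(x)|^2=0
\end{equation}
if and only if none of the groups $U_x^t$ has an eigenvector. In this case $\|e_\la\|_{L^\infty}=o(\la^{\frac{n-1}2})$.
\end{theorem}

Now let $M=S^2$. We identify vectors and covectors by means of $g$. Let $\pi:S^*M\to\G$ be the projection onto the space of oriented geodesics, and let $\iota$ denote reversal of direction. Then $\G/\iota\cong\R P^2$, and every nonzero normal Jacobi field has exactly two zeros per period \cite[\S2]{LM1}. Let $X$ generate the geodesic flow $\Phi_s$, let $V$ generate rotation of the fibers, and put $Z=[V,X]$. We regard $H$ as a function on either $S^*M$ or $\G$.

\begin{defn}\label{nondeg}
A metric $g\in\Zoll$ is \emph{nondegenerate} if
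\begin{itemize}
\item[(N1)] $H$ is a Morse function on $\G$;
\item[(N2)] there is no point where $VH=V^2H=V^3H=V^4H=0$;
\item[(N3)] there is no point where $dH=0$ and $V^2H=V^3H=0$.
\end{itemize}
\end{defn}

\subsection{Outline of the proof of Theorem \ref{main}}

The theorem follows from three propositions.

\begin{proposition}\label{pup}
If $g$ is nondegenerate, then \eqref{upper} holds.
\end{proposition}

\begin{proposition}\label{plow}
If $g$ is nondegenerate, then \eqref{lower} holds.
\end{proposition}

\begin{proposition}\label{pgen}
The nondegenerate metrics form an open dense subset of $\Zoll$.
\end{proposition}

By (N2), the level sets of $H$ in each fiber are finite. So Theorem \ref{crit} and Proposition \ref{pgen} already prove the conjecture for surfaces.

The rate has a geometric source. A Morse function on $\R P^2$ has a saddle. At some point $x$ of the corresponding geodesic, the curve $\pi(S^*_xM)$ is tangent to a separatrix, and this produces the power $\la^{1/3}$. The Hamilton flow of $H$ takes a time comparable to $\log\la$ to carry the relevant piece of this curve away from the saddle, and averaging over that time produces the logarithm.

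The difficulty in Proposition \ref{pgen} is that $H$ cannot be varied freely, because the metric must remain Zoll. We construct deformations of an arbitrary Zoll metric and test the variation of $H$ on those which oscillate rapidly near a pair of conjugate points.

\subsection{Related work}

The closest result known to us is due to Rivi\`ere \cite{R}. For Schr\"odinger operators on the round $S^2$, he obtains power improvements near points satisfying a condition on the Radon transform of the potential. Maci\`a and Rivi\`ere \cite{MR} use the flow of $H$ to constrain semiclassical measures. We know of no earlier Zoll metric shown to have submaximal growth.

We rely on Zelditch's formula for $H$ \cite{Z1,Z2} and on the twistor correspondence of LeBrun and Mason \cite{LM1,LM2}, who also introduced the method of deforming Zoll metrics by holomorphic disks. Logarithms at hyperbolic critical levels are familiar from \cite{CP,BPU,TZ}. Gaining a logarithm from tubes that do not return is an idea of \cite{CG}, and the joint trace formula for $A$ and $Q$ is studied in \cite{UZ}.

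\begin{rem}
For $n\ge3$ we prove only Theorem \ref{crit}. We do not settle the conjecture in those dimensions, where we have no substitute for the deformations of \S5.
\end{rem}

\subsection{Organization}

Theorem \ref{crit} is proved in \S2, Proposition \ref{pup} in \S3 and Proposition \ref{plow} in \S4. The deformations are constructed in \S5 and used in \S6 to prove Proposition \ref{pgen}.

\section{The ergodic criterion for $o(\la^{\frac{n-1}2})$ bounds}

Fix $\rho\in\mathcal S(\R)$ with $\rho\ge0$, $\rho(0)=1$ and $\hat\rho$ supported in a small interval about $0$. We have
\begin{equation}\label{proj}
\Pi_k=\frac1{2\pi}\int_{-\pi}^{\pi}e^{it(A-k-\mathfrak m/4)}\,dt .
\end{equation}
For $F\in C^\infty(\R)$, the operator $F(Q)$ is pseudodifferential with principal symbol $F(H)$. There are no geodesic loops shorter than $2\pi$, so $(e^{itA}F(Q))(x,x)$ is smooth for $0<|t|\le\pi$. The usual computation at $t=0$ \cite{H,DG} therefore gives the pre-trace formula
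\begin{equation}\label{pre}
\sum_{j\in I_k}F(\mu_j)|e_j(x)|^2=(2\pi)^{-n}k^{n-1}\int_{S^*_xM}F(H)\,d\xi+O_F(k^{n-2}),
\end{equation}
uniformly in $x$. If $F(\tau)=\rho(T(\tau-\mu))$, the integral equals
$$\frac1{2\pi T}\int\hat\rho(t/T)\,e^{-it\mu}\langle U_x^t1,1\rangle\,dt .$$
By von Neumann's theorem, this converges as $T\to\infty$ to the squared norm of the projection of $1$ onto the $\mu$-eigenspace of $U_x^t$. That number is the measure $m(x,\mu)$ of $\{H=\mu\}\cap S_x^*M$, and it vanishes exactly when the eigenspace is trivial.

Suppose that $m\equiv0$, and let $\e>0$. Given $(x_0,\mu_0)$, choose $T$ so that the integral is less than $\e$ for $(x,\mu)=(x_0,\mu_0)$. With this $F$, it remains less than $\e$ for $x$ near $x_0$, and $F\ge\frac12$ near $\mu_0$. Finitely many of the resulting product neighborhoods cover $M\times[-\|Q\|-1,\|Q\|+1]$. For $\delta$ smaller than a Lebesgue number of the cover and $k$ large, \eqref{pre} bounds the sum in \eqref{window} by $2\e k^{n-1}$. This proves \eqref{window}, and the sup-norm bound follows.

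Conversely, suppose that $m(x,\mu)>0$. Apply \eqref{pre} with $0\le F\le1$ supported in $[\mu-\delta,\mu+\delta]$ and $F(\mu)=1$. The upper limit in \eqref{window} is then at least $(2\pi)^{-n}m(x,\mu)$ for every $\delta$. \qed

\section{Proof of the $\la^{\frac13}(\log\la)^{-\frac12}$ bound}

In this section and the next, $g$ is nondegenerate and $h=(k+\frac12)^{-1}$. Unmarked norms are $L^2$ norms. We use the semiclassical calculus \cite{Zw} with left quantization. Elements of $\Hk$ satisfy $(hA-1)u=0$. Near $S^*M$, the operators $hA$ and $Q$ are semiclassical operators with principal symbols $|\xi|$ and $H$. For $u\in\Hk$ and $\mu$ in a fixed bounded interval, put
$$\|u\|_\mu=\|u\|+h^{-1}\|(Q-\mu)u\|.$$
Thus $\|e_j\|_{\mu_j}=1$.

\subsection{Reduction to a transversal}

Fix $\xi_0\in S^*M$. Choose coordinates $x=(s,y)$, orthonormal at the origin, with dual variables $(\sigma,\eta)$, such that $\xi_0=(0,0;1,0)$. Near $\xi_0$ write $S^*M=\{\sigma=p(s,y,\eta)\}$, and set
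$$q_s(y,\eta)=H\bigl(s,y,p(s,y,\eta),\eta\bigr).$$
For each $s$, $(y,\eta)$ are symplectic coordinates on $\G$ in which $H=q_s$. Also, $\eta$ is a coordinate on the fibers of $S^*M$. Extend $p$ and $q_s$ to compactly supported symbols. For a symbol $\chi$ supported near $\xi_0$, let
$$\Res_su=(\Op(\chi)u)(s,\cdot\,).$$

\begin{lemma}\label{slice}
For $u\in\Hk$ we have, in $L^2(\R)$ and uniformly in $s$,
$$\|\Res_su\|\lesssim\|u\|,\qquad (\Op(q_s)-\mu)\Res_su=\Res_s(Q-\mu)u+O(h\|u\|).$$
\end{lemma}

\begin{proof}
If $a$ is supported near $\xi_0$, then $(\sigma-p)a$ is a smooth multiple of $|\xi|-1$. Hence $(hD_s-\Op(p))\Op(a)u=O(h\|u\|)$ in $L^2(\R^2)$. The energy inequality gives $\sup_s\|(\Op(a)u)(s,\cdot)\|\lesssim\|u\|$, which includes the first claim. Since $q_s-H$ is also a multiple of $|\xi|-1$,
$$(\Op(q_s)-\mu)\Op(\chi)=\Op(\chi)(Q-\mu)+\Op(a_1)(hA-1)+h\Op(a_2)+O(h^\infty)$$
with $a_1,a_2$ supported near $\xi_0$. Apply this to $u$ and use the previous bound with $a=a_2$.
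\end{proof}

By compactness and a microlocal partition of unity, Proposition \ref{pup} reduces to the following claim. For each $\xi_0$, if the support of $\chi$ is small enough, then
\begin{equation}\label{goal}
\|\Res_se_j\|_{L^\infty}\lesssim h^{-\frac13}|\log h|^{-\frac12},\qquad j\in I_k.
\end{equation}
Let $\|u\|_\mu\le1$ and $v=\Res_su$. Then $v$ is microlocalized near $(0,0)$, and
\begin{equation}\label{qm}
\|v\|\lesssim1,\qquad\|(\Op(q_s)-\mu)v\|\lesssim h.
\end{equation}

\subsection{Analysis away from tangencies to separatrices}

In this subsection we may assume that $\mu$ is close to $H(\xi_0)$. Otherwise ellipticity gives $\|v\|\lesssim h$, and so $\|v\|_{L^\infty}\lesssim h^{1/2}$.

If $\partial_\eta q_0(0,0)\ne0$, we factor the symbol, and the energy inequality in $y$ shows that $v$ is bounded. If $\partial^2_\eta q_0(0,0)\ne0$, then \eqref{qm} implies $\|v\|_{L^\infty}\lesssim h^{-1/4}$ by the one-dimensional $L^4_tL^\infty_y$ Strichartz estimate \cite{KTZ}.

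Suppose that both derivatives vanish but $\partial_yq_0(0,0)\ne0$. Then $q_s-\mu$ is a nonvanishing multiple of $y-a(\eta)$, where $a$ depends smoothly on $(s,\mu)$. By (N2), $|a^{(m)}|\gtrsim1$ near $0$ with $m=3$ or $m=4$. Let $\hat v$ be the unitary semiclassical Fourier transform, and let $S'=a$. Then \eqref{qm} gives $\hat v=e^{-iS/h}b$ with $\|b\|+\|b'\|\lesssim1$. Up to a negligible error, we may cut $b$ off near $0$ in
\begin{equation}\label{inv}
v(y)=(2\pi h)^{-\frac12}\int e^{i(y\eta-S(\eta))/h}\,b(\eta)\,d\eta .
\end{equation}
Van der Corput's lemma yields $\|v\|_{L^\infty}\lesssim h^{-\frac12+\frac1{m+1}}\le h^{-3/10}$.

All of these bounds are better than \eqref{goal}.

\subsection{Analysis near a tangency}

The remaining case is
\begin{equation}\label{tang}
dq_0(0,0)=0,\qquad\partial_\eta^2q_0(0,0)=0.
\end{equation}
By (N1), $\pi(\xi_0)$ is a saddle of $H$. Let $\mu_*$ be its value. At $s=0$ one branch of $\{q_s=\mu_*\}$ is tangent to the $\eta$-axis. For small $s$ the other branch is therefore a graph $\eta=\alpha_s(y)$.

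Let $\partial_y\Theta(s,y)=\alpha_s(y)$ and replace $v$ by $e^{-i\Theta/h}v$. This preserves $|v|$. It also preserves \eqref{qm}, once $q_s$ is replaced by $q_s(y,\eta+\alpha_s(y))$. By the Morse lemma with parameters, the new symbol has the form
\begin{equation}\label{normal}
q=\mu_*+G(y,\eta)\,\eta\,(y-\beta(\eta)),\qquad G\ne0 .
\end{equation}
We suppress the dependence on $s$. At $s=0$ we have $\beta(0)=\beta'(0)=0$, and (N3) gives $\beta''(0)\ne0$. So $|\beta''|\gtrsim1$ for small $s$ and $\eta$.

Take a dyadic partition of unity $\sum_r\psi(\eta/r)=1$, $\eta\ne0$, with $\psi$ supported in $\frac12\le|\eta|\le2$. Put $v_r=\psi(hD/r)v$. Only $r\le r_1$ matter, where $r_1$ is as small as we wish if the support of $\chi$ is small.

\begin{lemma}\label{shell}
Let $r_0=h^{1/3}$. Uniformly in $s$ and $\mu$,
$$\|v_r\|_{L^\infty}\lesssim M_r:=h^{-\frac13}\min(r/r_0,\,r_0/r)^{\frac14}.$$
\end{lemma}

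\begin{proof}
The Cauchy--Schwarz inequality gives $\|v_r\|_{L^\infty}\lesssim(r/h)^{1/2}\|v_r\|$, which suffices for $r\le r_0$. Let $r>r_0$ and $E=\mu-\mu_*$.

Suppose that a symbol $b$ is supported where $|\eta|\approx r$ and $y$ is small, and that $\partial_y^l\partial_\eta^jb=O(r^{-1-j})$. By \eqref{normal}, $\partial_y^jq=O(r)$ on its support for $j\ge1$. Thus the $j$th term in the expansion of $\Op(b)\Op(q-\mu)$ is $O((h/r)^j)$, and \eqref{qm} gives
\begin{equation}\label{comp}
\|\Op(b\,(q-\mu))v\|\lesssim h/r .
\end{equation}
Fix a small constant $c_1$. We then take $r_1$ and the support of $\chi$ much smaller. Let $\chi_0(y)$ be a cutoff with small support which equals one where $v$ is localized.

If $|E|\ge c_1r$, then $|q-\mu|\gtrsim r$ on the support of $\chi_0(y)\psi(\eta/r)$. Taking $b=\chi_0\psi(\eta/r)/(q-\mu)$ gives $\|v_r\|\lesssim h/r$, and hence $\|v_r\|_{L^\infty}\lesssim1$.

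Suppose that $|E|<c_1r$. For small $\tau$ the implicit function theorem gives
$$G\cdot(y-\beta)-\tau=F(y,\eta,\tau)\bigl(y-\beta(\eta)-\tau\tilde a(\eta,\tau)\bigr),$$
with $F$ and $\tilde a$ smooth and nonvanishing. Put $\tau=E/\eta$, so that $|\tau|\le2c_1$. Then
$$q-\mu=\eta F\cdot(y-a(\eta)),\qquad a(\eta)=\beta(\eta)+(E/\eta)\,\tilde a(\eta,E/\eta).$$
By \eqref{comp} with $b=\chi_0\psi(\eta/r)/(\eta F)$, we have $\|(y-a(hD))v_r\|\lesssim h/r$. So $\hat v_r=e^{-iS/h}b_r$, where $S'=a$, $b_r$ is supported in $|\eta|\approx r$, and $\|b_r'\|\lesssim1/r$. It follows that
$$\|b_r\|_{L^\infty}+\|b_r'\|_{L^1}\lesssim r^{-\frac12}.$$

Writing $\tilde a_0=\tilde a(0,0)$, we compute
$$a''=\beta''+E\eta^{-3}\bigl(2\tilde a_0+O(c_1)\bigr),\qquad a'''=\beta'''-E\eta^{-4}\bigl(6\tilde a_0+O(c_1)\bigr).$$
If $|E|\le c_2r^3$ with $c_2$ small, then $|a''|\gtrsim1$. Otherwise $|a'''|\gtrsim1/r$, provided that $r_1$ is small. Van der Corput's lemma, applied to \eqref{inv} for $v_r$, gives
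$$\|v_r\|_{L^\infty}\lesssim h^{-\frac12}r^{-\frac12}\max\bigl(h^{\frac13},(hr)^{\frac14}\bigr)=h^{-\frac14}r^{-\frac14}=M_r. \qedhere$$
\end{proof}

\subsection{Averaging over logarithmic times}

The sum of $M_r$ over dyadic $r\notin[h^{2/5},h^{1/4}]$ is $O(h^{-\frac13+\frac1{60}})$, and the sum over all dyadic $r$ is $O(h^{-\frac13})$. Fix $x=(s,y)$ and consider the linear functional $L_r(u)=v_r(y)$ on $\Hk$. To prove \eqref{goal} it is enough to show that
\begin{equation}\label{loggain}
|L_r(e_j)|^2\lesssim M_r^2\,|\log h|^{-1},\qquad h^{\frac25}\le r\le h^{\frac14}.
\end{equation}

Lemma \ref{shell} says that $|L_r(u)|\lesssim M_r\|u\|_\mu$ for every $\mu$. By duality,
\begin{equation}\label{unit}
\sum_{j\in I_k,\ |\mu_j-\mu|\le h}|L_r(e_j)|^2\lesssim M_r^2 .
\end{equation}
Let $\chi_1\in C_0^\infty(\R)$ satisfy $\chi_1\ge0$ and $\chi_1(0)=1$, and set
$$B=e^{i\Theta/h}\psi(hD_y/r)e^{-i\Theta/h}\Op(\chi)\,\chi_1\bigl(h^{-\frac9{20}}(hA-1)\bigr).$$
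Then $|L_r(u)|=|Bu(x)|$ on $\Hk$, and so
$$R(t):=\sum_{j\in I_k}e^{it\mu_j/h}|L_r(e_j)|^2=\bigl(B\,\Pi_k\,e^{itQ/h}B^*\bigr)(x,x).$$
We claim that there are constants $t_0,\e>0$ such that
\begin{equation}\label{noreturn}
R(t)=O(h^\infty),\qquad t_0\le|t|\le T:=\e|\log h|.
\end{equation}

The symbol of $B$ lies in the class $S_{9/20}$. Use on $\G$ the coordinates of \eqref{normal} for $s=0$. The branch $\eta=\alpha_s(y)$ is the same curve in $\G$ for all $s$, and $h^{9/20}\ll r$. Therefore the microsupport of $B$ projects into a set
$$\Sigma=\{r/C\le|\eta|\le Cr,\ |y|\text{ small}\}\subset\G.$$

The flow of $|\xi|$ on $T^*M\setminus0$ covers the identity of $\G$. The flow of $H$ covers the Hamilton flow of $q$, with speed $1/|\xi|$. In the symplectic coordinates $(y',\eta)$, where $y'=y-\beta(\eta)$, the latter flow is
$$\dot\eta=-\eta\,(G+y'\partial_{y'}G),\qquad \dot y'=y'\,(G+\eta\,\partial_\eta G).$$
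In one time direction, then, $|\eta|$ grows and $|y'|$ decays exponentially. An orbit starting in $\Sigma$ stays in the coordinate patch for a time $\gtrsim\log(1/r)\gtrsim|\log h|$. After a fixed time $t_0$ it satisfies $|\eta|\ge2Cr$.

If $\e$ is small, Egorov's theorem holds for $|t|\le T$ in a class $S_\delta$ with $\frac9{20}<\delta<\frac12$ (see \cite{DyG,Zw}). Since $r\gg h^\delta$, we obtain $Be^{it_1A}e^{itQ/h}B^*=O(h^\infty)$ for $|t_1|\le\pi$, $t_0\le|t|\le T$ and one sign of $t$. The other sign follows by taking adjoints. Together with \eqref{proj}, this proves \eqref{noreturn}.

For $\mu=\mu_j$, the positivity of $\rho$ gives
$$|L_r(e_j)|^2\le\sum_{l\in I_k}\rho\bigl(T(\mu_l-\mu)/h\bigr)|L_r(e_l)|^2=\frac1{2\pi T}\int\hat\rho(t/T)e^{-it\mu/h}R(t)\,dt .$$
By \eqref{noreturn} we may insert a fixed cutoff in $t$ equal to one on $[-t_0,t_0]$. The Fourier transform of its product with $\hat\rho(t/T)$ decays rapidly, uniformly in $T\ge1$. So the right side is
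$$\lesssim T^{-1}\sum_{l\in I_k}\bigl(1+|\mu_l-\mu|/h\bigr)^{-2}|L_r(e_l)|^2+O(h^\infty)\lesssim M_r^2/T,$$
by \eqref{unit}. This proves \eqref{loggain} and Proposition \ref{pup}. \qed

\section{$\Omega(\la^{\frac13}(\log\la)^{-\frac12})$ bounds at a saddle}

We first count the eigenvalues in a window of width $h$.

\begin{lemma}\label{count}
Uniformly in $\mu$, $\#\{j\in I_k:|\mu_j-\mu|\le h\}\lesssim|\log h|$.
\end{lemma}

\begin{proof}
Take $\chi_1$ as above, with small support. By positivity it suffices to bound the trace of
$$\chi_1(hA-1)\,\rho(A-h^{-1})\,\rho((Q-\mu)/h).$$
Insert the small-time parametrix for $e^{i(t_1hA+tQ)/h}$. The trace becomes a finite sum of integrals $h^{-2}\int e^{i\phi/h}a\,dt_1\,dt\,dx\,d\xi$, where
$$\phi=t_1(|\xi|-1)+t(H-\mu)+O(t_1^2+t^2)$$
and the remainder does not depend on $\mu$. The Hessian in $(t_1,|\xi|)$ is nondegenerate. For $t=0$ the critical point is $(0,1)$ and the critical value is $0$. Stationary phase in these two variables leaves
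$$h^{-1}\int\!\!\int_{S^*M}e^{it(H_t-\mu)/h}\,\tilde a\;d\xi\,dt+O(1),$$
where $H_t$ is smooth in $t$, $H_0=H$, and $\tilde a$ is bounded in $C_0^\infty$.

By (N1), near each point of $S^*M$ either $dH\ne0$ or $H$ has nondegenerate Hessian in two of the three variables. This persists for $H_t$ when $t$ is small. The inner integral is therefore $O(\min(1,h/|t|))$, and the lemma follows.
\end{proof}

Since $H$ descends to a Morse function on $\R P^2$, which has Euler characteristic one, it has a saddle $\gamma$. Let $\mu_*=H(\gamma)$. A null vector of the Hessian of $H$ at $\gamma$ is a Jacobi field along $\gamma$, and this field has a zero. Let $\xi_0$ be the direction of $\gamma$ at that zero. Then \eqref{tang} holds. Take $\chi=1$ near $\xi_0$, with small support, and consider $\Res=\Res_0:\Hk\to L^2(\R)$.

The kernel of $\Res\Res^*$ is the restriction of that of $\Op(\chi)\Pi_k\Op(\chi)^*$ to $s=s'=0$. Only small $t$ contribute in \eqref{proj}, because every orbit has least period $2\pi$. The parametrix then has phase
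$$(y-y')\eta+t(|\xi|-1)+O(t^2).$$
Stationary phase in $(t,\sigma)$ shows that $\Res\Res^*$ is a semiclassical operator of order zero on $\R$. Its principal symbol is $|\chi|^2/(2\pi\partial_\sigma|\xi|)$ evaluated at $\sigma=p$, which is positive at the origin.

Let $f(y)=h^{-2/3}\exp(-h^{-4/3}y^2)$ and $u_*=\Res^*f\in\Hk$. The function $f$ is microlocalized at the origin, so
$$\|f\|_{L^1}\approx1,\qquad\|u_*\|^2\approx\|f\|^2\approx h^{-\frac23}.$$
By \eqref{tang}, $q_0-\mu_*=y^2a_1+y\eta\,a_2+\eta^3a_3$ with bounded symbols $a_i$. Each of $y^2f$, $y\,hDf$ and $(hD)^3f$ has norm $O(h\|f\|)$. Hence $\|\Op(q_0-\mu_*)^*f\|\lesssim h\|f\|$. The adjoint of the identity in Lemma \ref{slice} now gives
$$\|(Q-\mu_*)u_*\|\lesssim h\|u_*\|.$$

By Chebyshev's inequality there is a constant $C_0$ such that
$$\sum_{j\in I_k,\ |\mu_j-\mu_*|\le C_0h}|\langle\Res e_j,f\rangle|^2\ge\tfrac12\|u_*\|^2\gtrsim h^{-\frac23}.$$
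By Lemma \ref{count} the sum has $O(|\log h|)$ terms. Finally, $\Op(\chi)$ is uniformly bounded on $L^\infty$, so $|\langle\Res e_j,f\rangle|\lesssim\|e_j\|_{L^\infty}$. This proves Proposition \ref{plow}. \qed

\section{Deformations of an arbitrary Zoll metric}

Fix $g\in\Zoll$. We identify the unit bundles of all metrics conformal to $g$ with the bundle $\Sb$ of directions. The rotations $R_\theta$ of the fibers and their generator $V$ are the same for all these metrics.

A function $F$ on $\Sb$ has a fiberwise Fourier series $\sum F_l$, with $VF_l=ilF_l$. We call $F_l$ its $l$th mode. We call $F$ odd if $F\circ\iota=-F$, where $\iota=R_\pi$.

\begin{proposition}\label{deform}
Let $f_1,\dots,f_N$ be smooth real odd functions on $\G$. Then there is a smooth family $g_t=e^{2u_t}g\in\Zoll$, for $t$ near $0$ in $\R^N$, such that $u_0=0$ and
$$\partial_{t_i}u_t|_{t=0}=(Zf_i)_0 .$$
\end{proposition}

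The operator $f\mapsto(Zf)_0$ is known from the work of Pestov and Uhlmann \cite{PU} on the geodesic X-ray transform.

\subsection{Three complex first integrals}

Let $g=e^{2\varphi}|dz|^2$ in an isothermal chart, let $\theta$ be the angle of a direction, and put $\zeta=e^{i\theta}$. The contact form is $\alpha=e^\varphi\operatorname{Re}(\zeta^{-1}dz)$, and $d\alpha(V,Z)=1$. Write $d\alpha=\pi^*\varpi$. We have $X=\eta_++\eta_-$ and $Z=i(\eta_+-\eta_-)$, where
\begin{align*}
\eta_+(b\zeta^l)&=e^{(l-1)\varphi}\partial_z(e^{-l\varphi}b)\,\zeta^{l+1},\\
\eta_-(b\zeta^l)&=e^{-(l+1)\varphi}\partial_{\bar z}(e^{l\varphi}b)\,\zeta^{l-1}.
\end{align*}
If $XF=0$ and $F$ has a lowest mode $F_l$, then $\eta_-F_l=0$. So $F_l$ defines a holomorphic $l$-differential, and on $S^2$ these vanish for $l\ge1$. Thus a first integral with no negative modes is constant.

We use the following theorem of LeBrun and Mason (\cite{LM1}; see also the introduction of \cite{LM2}). Let $\mathbb D\to S^2$ be the bundle of closed disks with fiber coordinate $\zeta^2$, whose boundary is $\Sb/\iota$. There is a continuous map $\Psi:\mathbb D\to\C P^2$, holomorphic inside each fiber, with these properties:
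\begin{itemize}
\item on $\partial\mathbb D$ it is the projection to $\G/\iota$ followed by a smooth embedding;
\item it maps the interior diffeomorphically onto the complement of the embedded surface;
\item it maps the zero section onto the conic $\{w\cdot w=0\}$.
\end{itemize}
Here the dot denotes the standard bilinear product on $\C^3$.

The quadric $\mathcal Q=\{w\cdot w=1\}\subset\C^3$ is the double cover of the complement of the conic. The group $\pi_1(\Sb)$ is generated by a fiber, whose image winds twice around the conic. So $\Psi$ lifts to a map from the punctured $\zeta$-disks into $\mathcal Q$. The lift is odd and has a simple pole at $\zeta=0$. Its boundary values form a smooth odd map
$$w:\Sb\to\mathcal Q,\qquad Xw=0,\qquad w=w_{-1}+w_1+w_3+\cdots .$$

Since $\eta_-w_{-1}=0$, we have $w_{-1}=e^{\varphi}\zeta^{-1}v(z)$, where $v$ is a triple of holomorphic vector fields and $[v]$ parametrizes the conic. From $v\cdot v=v\cdot v'=0$ we get $v\times v'=cv$. The factor $c$ is a global holomorphic function, hence a constant. It is nonzero because $[v]$ is an immersion.

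Define a holomorphic symplectic form $\Upsilon$ on $\mathcal Q$ by
$$Y\times Y'=2c\,\Upsilon(Y,Y')\,w,\qquad Y,Y'\in T_w\mathcal Q .$$
We claim that
\begin{equation}\label{sympl}
w^*\Upsilon=d\alpha .
\end{equation}
Indeed, $w^*\Upsilon=F\,d\alpha$ with $XF=0$, and $Vw\times Zw=2cFw$. The lowest mode of $Vw$ is $-iw_{-1}$. That of $Zw$ is $2i\eta_+w_{-1}=2i(v'+2\varphi_zv)$. So the lowest mode of $Vw\times Zw$ is $2cw_{-1}$. It follows that $F$ has no negative modes and $F_0=1$. Hence $F=1$.

In particular, $Vw$ and $Zw$ form a complex basis of $T_w\mathcal Q$. Thus $w:\G\to\mathcal Q$ is a totally real immersion, and it is Lagrangian for $\operatorname{Im}\Upsilon$.

\subsection{Proof of Proposition \ref{deform}}

\emph{Step 1: moving the immersion.} The map
$$(\gamma,Y)\mapsto\frac{w+i\,dw(Y)}{(1-dw(Y)\cdot dw(Y))^{1/2}}$$
is an odd local diffeomorphism from a neighborhood of the zero section of $T\G$ into $\mathcal Q$. Pull $\operatorname{Im}\Upsilon$ back by it. Move the zero section by the time-one Hamilton flow of $\sum t_if_i$, lifted to $T\G$, and map back to $\mathcal Q$. The form and the Hamiltonian are both odd, so the flow commutes with the involution.

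We obtain odd maps $w_t:\G\to\mathcal Q$ for which $\varpi_t=w_t^*\Upsilon$ is real. Let a dot over a letter denote $\partial_{t_i}$ at $t=0$, and write $f=f_i$. With the convention that $\operatorname{Im}\Upsilon(\dot w,dw(Y))=df(Y)$, \eqref{sympl} gives
\begin{equation}\label{wdot}
\dot w=i\bigl((Zf)\,Vw-(Vf)\,Zw\bigr)+\text{a real combination of }Vw,\ Zw .
\end{equation}

\emph{Step 2: moving the disks.} Fix $\xi\in\Sb$. Regard functions on $\Sb$ as loops $\theta\mapsto F(R_\theta\xi)$, and let $\zeta=e^{i\theta}$. Let $\mathcal P$ be the subspace of the odd loops in $H^1(S^1;\C^3)$ consisting of those with only positive modes. We seek $m\in\R$ and real functions $a,b,\varrho\in H^1(S^1)$, with $a,\varrho$ even, $b$ odd and $\int\varrho=0$, such that
\begin{equation}\label{RH}
e^{\varrho(\theta)}\,w_t\Bigl(\pi\bigl(\exp(a(\theta)V+b(\theta)Z)R_\theta\xi\bigr)\Bigr)-e^mw_{-1}(\xi)\zeta^{-1}\in\mathcal P .
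\end{equation}
Here $\exp$ is the time-one flow, with $\theta$ fixed. The left side is odd because $\iota_*V=V$ and $\iota_*Z=-Z$. It depends smoothly on the unknowns and on $(t,\xi)$. For $t=0$ we have the zero solution.

To linearize, introduce
$$\mathbf e_1=\tfrac12\zeta(w+iVw),\qquad \mathbf e_2=\tfrac12\zeta^{-1}(w-iVw),\qquad \mathbf e_3=Zw .$$
These loops are even and have no negative modes, and $\mathbf e_1=w_{-1}(\xi)$ at $\zeta=0$. By \eqref{sympl}, their determinant is the nonzero constant $-ic$. So an odd loop lies in $\mathcal P$ exactly when its three coefficients in this frame have only positive modes. Modulo $\mathcal P$, the linearization of \eqref{RH} is
\begin{multline}\label{lin}
a\,Vw+b\,Zw+\varrho w-m\,w_{-1}(\xi)\zeta^{-1}\\
\equiv(\varrho-ia-m)\zeta^{-1}\mathbf e_1+(\varrho+ia)\zeta\,\mathbf e_2+b\,\mathbf e_3 .
\end{multline}
The right side records the nonpositive modes of $\varrho-ia-m$, the negative modes of its conjugate, and the negative modes of $b$. These data determine the real unknowns and can be prescribed freely. So the linearization is an isomorphism onto the odd loops modulo $\mathcal P$.

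The implicit function theorem gives a unique small solution, smooth in $(t,\xi)$, for all $\xi$ and small $t$. The first term of \eqref{RH} has bilinear square $e^{2\varrho}$. This function is real, and it has no negative modes because $w_{-1}\cdot w_{-1}=0$. So it is constant, and $\varrho=0$.

By uniqueness, rotating $\xi$ translates $a$ and $b$ and does not change $m$. Thus $m=u_t$ is a smooth function on $S^2$. Also,
$$\Xi_t(\xi)=\exp\bigl(a(0)V+b(0)Z\bigr)\xi$$
is a smooth family of diffeomorphisms of $\Sb$ near the identity. The map $W=w_t\circ\pi\circ\Xi_t:\Sb\to\mathcal Q$ is odd, and its lowest mode is
\begin{equation}\label{lowest}
W_{-1}=e^{u_t}w_{-1}=e^{\varphi+u_t}\zeta^{-1}v(z).
\end{equation}

\emph{Step 3: the metrics are Zoll.} Let $\Omega=W^*\Upsilon$, a real closed two-form, and let $\alpha_t$ be the contact form of $g_t=e^{2u_t}g$. By \eqref{lowest} and $v\times v'=cv$,
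$$\partial_\theta W\times\partial_zW=-ic\,e^{2(\varphi+u_t)}\zeta^{-2}v+\text{nonnegative modes},$$
while $\partial_\theta W\times\partial_{\bar z}W$ has only nonnegative modes. These cross products equal $2c\,\Omega(\partial_\theta,\partial_z)W$ and $2c\,\Omega(\partial_\theta,\partial_{\bar z})W$. Comparing lowest modes, we find that
$$\Omega(\partial_\theta,\partial_z)=-\tfrac i2e^{\varphi+u_t}\zeta^{-1}+\text{positive modes},$$
and that $\Omega(\partial_\theta,\partial_{\bar z})$ has only positive modes. These two functions are complex conjugates. Hence
$$\Omega(\partial_\theta,\partial_z)=-\tfrac i2e^{\varphi+u_t}\zeta^{-1}=d\alpha_t(\partial_\theta,\partial_z).$$

So $\Omega-d\alpha_t$ is closed and annihilates $V$, and is therefore pulled back from $S^2$. It is also odd under $\iota$, so it vanishes. Thus
$$d\alpha_t=\Xi_t^*\pi^*\varpi_t .$$
The orbits of the geodesic flow of $g_t$ are consequently the circles $\Xi_t^{-1}(\pi^{-1}\gamma)$, $\gamma\in\G$. For small $t$ they project to simple closed curves.

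By homotopy, $\varpi_t=\varpi+d\beta_t$ for some one-form $\beta_t$ on $\G$. Then $\alpha_t-\Xi_t^*(\alpha+\pi^*\beta_t)$ is closed on $\Sb\cong\R P^3$, hence exact. So every geodesic of $g_t$ has length $2\pi$, and $g_t\in\Zoll$.

\emph{Step 4: the derivative.} By \eqref{wdot},
$$\dot W=(a'+iZf)\,Vw+(b'-iVf)\,Zw$$
with $a',b'$ real. By \eqref{lowest}, $\dot W-\dot u\,w_{-1}\in\mathcal P$. The identity \eqref{lin} holds for complex coefficients too. It shows that the mode zero of $-i(a'+iZf)-\dot u$ vanishes. Taking real parts gives $\dot u=(Zf)_0$. \qed

\section{Generic Zoll metrics are nondegenerate}

For $\xi\in\Sb$, let $\gamma=\gamma_\xi$ be its geodesic and $\nu$ the positive unit normal. Let $K$ be the curvature and $K_\nu=dK(\nu)$. We identify normal Jacobi fields with solutions of $J''+KJ=0$. Let $\omega(\cdot,t)$ be the solution with value $0$ and derivative $1$ at $t$. Note that $\omega(s,t)=-\omega(t,s)$.

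Zelditch's formula (\cite{Z1,Z2}; see also \cite{MR}) can be written as
\begin{equation}\label{Hform}
H(\xi)=-\frac1{8\pi}\int_0^{2\pi}K\,ds+\frac1{48\pi}\iint_{0<t<s<2\pi}K_\nu(s)K_\nu(t)\,\omega(s,t)^3\,dt\,ds .
\end{equation}
It is usually stated in a basis of Jacobi fields. To pass between the two forms, expand $\omega$ in that basis and use $\int_0^{2\pi}K_\nu J^3\,ds=0$. This integral is a multiple of the cubic term in the generating function of the Poincar\'e map, and that map is the identity. Of the constants in \eqref{Hform}, we shall use only that the second is nonzero.

Consider the three maps $\Sb\to\R^4$ given by
\begin{equation}\label{tuples}
\begin{gathered}
(VH,\,ZH,\,V^2H,\,ZVH),\qquad(VH,\,V^2H,\,V^3H,\,V^4H),\\
(VH,\,ZH,\,V^2H,\,V^3H).
\end{gathered}
\end{equation}
Conditions (N1), (N2) and (N3) say, respectively, that these maps have no zeros. For (N1), recall that every line in $T_\gamma\G$ is spanned by $\pi_*V$ at some point of $\gamma$. The equivalences remain true if $Z$ is replaced by any vector field completing $X,V$ to a frame. By \eqref{Hform} and compactness, nondegeneracy is an open condition. It remains to prove density.

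\subsection{Two lemmas}

We write $\delta$ for the first variation under $g\mapsto e^{2tu}g$, and $u_f=(Zf)_0$.

\begin{lemma}\label{sard}
Let $g\in\Zoll$, and let $F:\Sb\to\R^4$ depend smoothly on the metric in the conformal class of $g$. Suppose that at no point $\xi$ does a nontrivial linear combination of the components of $\delta F(\xi)$ vanish on $u_f$ for all odd $f\in C^\infty(\G)$. Then $F$ has no zeros for some Zoll metrics arbitrarily close to $g$.
\end{lemma}

\begin{proof}
By compactness there are $f_1,\dots,f_N$ such that the vectors $\delta F(\xi)[u_{f_i}]$ span $\R^4$ for every $\xi$. Take the family $g_t$ of Proposition \ref{deform}. The map $(t,\xi)\mapsto F_{g_t}(\xi)$ is a submersion for small $t$, so its zero set has dimension $N+3-4$. The projection of this set to $\R^N$ has measure zero.
\end{proof}

If $D$ is a differential operator of order at most $N$, its \emph{normal coefficient} at $\gamma(s)$ is the coefficient of $\partial_\nu^N$. Equivalently, it is the value of the top-order polynomial of $D$ on the unit conormal.

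\begin{lemma}\label{test}
Let $J$ be a nonzero Jacobi field along $\gamma$, with zeros $s_0,s_1$ in a period. Let $\ell$ be a distribution on $S^2$. Suppose that for $u$ supported near $\gamma(s_0)$ and $\gamma(s_1)$,
$$\ell(u)=\int(D_su)(\gamma(s))\,ds,$$
where $D_s$ is a smooth family of operators of order at most $N$ with normal coefficient $c(s)$. If $\ell(u_f)=0$ for all odd $f$, then
$$c(s_0)J'(s_0)^N=c(s_1)J'(s_1)^N .$$
\end{lemma}

\begin{proof}
Choose a real function $\phi$ near $\gamma\in\G$ such that $\phi(\gamma)=0$ and $d\phi(Y)=YJ'-Y'J$ for Jacobi fields $Y\in T_\gamma\G$. At the point $\dot\gamma(s)\in\Sb$ we then have
$$V\phi=-J(s),\qquad Z\phi=J'(s).$$
Let $\chi\in C^\infty(\G)$ have small support, with $\chi(\gamma)=1$. Take $f=\chi e^{i\la\phi}-(\chi e^{i\la\phi})\circ\iota$, which is allowed by linearity. Then
$$u_f(x)=\frac1\pi\int_{\Sb_x}Z(\chi e^{i\la\phi})\,d\theta .$$
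Outside small neighborhoods of $\gamma(s_0)$ and $\gamma(s_1)$, we have $V\phi\ne0$ on the support of the integrand. There $u_f=O(\la^{-\infty})$ with all its derivatives.

Thus $\ell(u_f)$ is, up to a negligible error, an oscillatory integral in $(s,\theta)$, where $\theta$ is the small angle with $\dot\gamma(s)$. The phase is $-\theta J(s)+O(\theta^2)$. Its critical points are $(s_i,0)$, with critical value $0$, signature $0$ and Hessian determinant $-J'(s_i)^2$. At these points $d_x\phi$ is $J'(s_i)$ times the unit conormal. So the leading amplitude there is $\pi^{-1}(i\la)^{N+1}c(s_i)J'(s_i)^{N+1}$, and stationary phase gives
$$\ell(u_f)=2i^{N+1}\la^N\sum_{l=0,1}\sgn J'(s_l)\;c(s_l)J'(s_l)^N+O(\la^{N-1}).$$
The two signs are opposite, and the lemma follows.
\end{proof}

We shall apply this to integrals like those in \eqref{Hform}. We have $\delta K=-\Delta u-2Ku$. The variations of $\gamma$, of $\nu$ and of the Jacobi fields solve linear differential equations along $\gamma$ whose sources involve at most two derivatives of $u$. By the formulae of Duhamel and Fubini, the variation of such an integral has the form $\int(D_su)(\gamma(s))\,ds$, plus terms supported at the endpoints. Here $D_s$ is piecewise smooth in $s$ and has order at most three. The only third-order term comes from $-\partial_\nu\Delta u$ in $\delta K_\nu$, which has normal coefficient $-1$.

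\subsection{A preliminary perturbation}

Let $\tau(\xi)$ be the first positive zero of $\omega(\cdot,0)$, and set
$$\kappa(\xi)=\int_0^{\tau(\xi)}K_\nu(s)\,\omega(s,0)^3\,ds .$$
Given $g\in\Zoll$, fix $\e>0$ with $5\e<\min\tau$. We apply Lemma \ref{sard} to
$$F(\xi)=\bigl(\kappa(\Phi_{j\e}\xi)\bigr)_{j=1}^4 .$$

Suppose that $\ell=\sum a_j\,\delta F_j(\xi)$ annihilates every $u_f$. Let $s_0\in(4\e,5\e)$, and let $s_1$ be the next zero of $J=\omega(\cdot,s_0)$. The point $s_0$ lies inside each of the four intervals of integration. By Sturm's separation theorem, $s_1$ lies beyond all of them, and $s_1<2\pi$. With $N=3$, the normal coefficient of $\ell$ is therefore $-\sum a_j\,\omega(s_0,j\e)^3$ at $s_0$ and zero at $s_1$. Lemma \ref{test} gives
$$\sum_{j=1}^4a_j\,\omega(s_0,j\e)^3=0,\qquad 4\e<s_0<5\e .$$
The four Jacobi fields $\omega(\cdot,j\e)$ are pairwise independent. By the Vandermonde determinant, their cubes are linearly independent on every interval. So all $a_j$ vanish.

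After an arbitrarily small perturbation in $\Zoll$ we may thus assume that $F$ has no zeros. In particular:
\begin{equation}\label{twist}
\text{for each $\xi$ there is an $s_0\in(0,\tau(\xi))$ with $\kappa(\Phi_{s_0}\xi)\ne0$.}
\end{equation}
By compactness this is an open condition on $g$.

\subsection{Proof of Proposition \ref{pgen}}

Assume \eqref{twist}, and keep $Z$ fixed while the metric varies. We check the hypothesis of Lemma \ref{sard} for each map in \eqref{tuples}. A nontrivial combination of its components is $\mathcal DH$, where $\mathcal D$ is a polynomial in $Z$ and $V$ of some degree $d$. Its top part, with $Z$ and $V$ treated as commuting variables, is a nonzero homogeneous polynomial $P$.

By \eqref{Hform}, $\delta H(\xi)$ has order three, with normal coefficient
$$c(s)=-\frac1{48\pi}\int_0^{2\pi}\sgn(s-t)\,K_\nu(t)\,\omega(s,t)^3\,dt,\qquad0<s<2\pi .$$
Let $Y_0$ and $J_0$ be the Jacobi fields with initial data $(1,0)$ and $(0,1)$. Moving $\xi$ along $Z$ or $V$ moves $\gamma_\xi(s)$ with velocity $Y_0(s)\nu$ or $J_0(s)\nu$. Hence $\ell=\mathcal D\,\delta H(\xi)$ has order $N=d+3$ and normal coefficient
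$$c(s)\,P\bigl(Y_0(s),J_0(s)\bigr).$$

Let $s_0$ be as in \eqref{twist}, let $J=\omega(\cdot,s_0)$, and let $s_1\in(s_0,2\pi)$ be the other zero of $J$. Wronskians are constant, so for $i=0,1$,
$$\bigl(Y_0(s_i)J'(s_i),\,J_0(s_i)J'(s_i)\bigr)=\bigl(J'(0),-J(0)\bigr).$$
Also $\omega(s_i,t)=-J(t)/J'(s_i)$, and therefore
$$c(s_1)J'(s_1)^3-c(s_0)J'(s_0)^3=\frac1{24\pi}\int_{s_0}^{s_1}K_\nu J^3\,dt=\frac{\kappa(\Phi_{s_0}\xi)}{24\pi}\ne0 .$$
If $\ell$ annihilated every $u_f$, Lemma \ref{test} would give $P(J'(0),-J(0))=0$. This would hold for an interval of values of $s_0$, hence for an open set of directions in $\R^2$. That contradicts $P\ne0$.

So Lemma \ref{sard} applies to each of the three maps. Since \eqref{twist} and (N1)--(N3) are open conditions, three successive small perturbations produce a nondegenerate Zoll metric. This proves Proposition \ref{pgen}, and with it Theorem \ref{main}. \qed

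\end{document}
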